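\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,textwidth=6.35in,textheight=8.8in,centering]{geometry}
\usepackage{mathtools,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\bN}{\mathbf N}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\depth}{\operatorname{depth}}
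\newcommand{\pd}{\operatorname{pd}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\GL}{\operatorname{GL}}

\title[Domains without finite modules of depth three]{Complete local domains without\\ finite modules of depth three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A complete local domain of dimension at least two has a finitely generated
module of depth at least two, namely its normalization. We prove that in
characteristic zero this is all that remains of the small Cohen--Macaulay
conjecture. For every $d\geq3$ we construct a $d$-dimensional complete
normal local domain over $\C$, with an isolated singularity, over which
every nonzero finitely generated module has depth at most two. Every
complete local domain containing $\Q$ has a finite extension domain with
the same depth bound. In mixed characteristic there is a finite extension
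domain over which every faithful finite module has depth at most three.
The rings are obtained by imposing a three-dimensional obstruction along
many linear projections at once. A multiplicity estimate carries the
obstruction to a general projection, where it bounds the Koszul homology
of high powers of the remaining parameters. This bound is incompatible
with depth three.
\end{abstract}
\maketitle

\section{Introduction and the main statement}\label{sec:introduction}

Hochster's \emph{small Cohen--Macaulay conjecture} \cite{Hochster1973}
predicted that a complete local domain $R$ always has a nonzero finitely
generated module whose depth is $\dim R$. It is true in dimension at most
two, by normalization. In higher dimension, normalization still supplies a
module of depth at least two.

The conjecture is now known to fail. Anghel \cite{Anghel2} found section
rings of complex surfaces with no graded maximal Cohen--Macaulay module.
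Chen \cite{Chen} and OpenAI \cite{OpenAI} gave arguments for arbitrary
modules over the completed rings. Isolated singularities of every
dimension $d\geq3$ followed in \cite{Anghel3}. Anghel and Chindea
\cite{AC1,AC2} then excluded lim Cohen--Macaulay and weakly lim
Cohen--Macaulay sequences, and gave examples of mixed characteristic.

These results rule out depth $d$ in dimension $d$. They leave open how much
depth a complete local domain is guaranteed to carry. One could still hope
for modules of depth $d-1$, or for some bound that grows with $d$,
particularly since a module may be supported on any closed subset. We show
that the normalization already gives the best general bound.

\begin{theorem}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic zero and let
$d\geq3$. There is a complete normal local domain $R$ of dimension $d$,
with coefficient field $k$ and an isolated singularity, such that
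\[
 \depth_RM\leq2
\]
for every nonzero finitely generated $R$-module $M$.
\end{theorem}

No assumption is made on the support of $M$. Thus $R$ has no
Cohen--Macaulay module of any dimension from $3$ to $d$, and every quotient
domain of $R$ of dimension at least three is a counterexample to Hochster's
conjecture.

Theorem~\ref{thm:main} comes from a criterion that depends only on an
Artinian quotient of $R$. Let $k$ be any field of characteristic zero, and
put $A=k[x,y,z]$ and $\nn=(x,y,z)$. Let $B$ be a nonnegatively graded
finite $A$-algebra such that $Y=\Proj B$ is a smooth, geometrically
connected surface. Write $f:Y\to\PP^2$ for the resulting finite morphism
and $H$ for the pullback of a line. We assume Anghel's inequality between
degree and signature:
\begin{equation}\label{eq:hypothesis}
 \delta:=H^2\ <\ \sigma:=K_Y^2-8\chi(\OO_Y).
\end{equation}
Let $S=k[[X_1,\ldots,X_d]]$, with maximal ideal $\mm$, and put $e=d-3$. A
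matrix $h\in\GL_d(k)$ defines new coordinates on $S$ by
\begin{equation}\label{eq:coordinates}
 (X_1,\ldots,X_d)^{\mathsf T}=h\,(x,y,z,w_1,\ldots,w_e)^{\mathsf T},
\end{equation}
and hence an embedding $\iota_h:A\to S$. Let $\Gamma_K$ be the set of
invertible matrices with entries in $\{1,\ldots,K\}$. For a finite
$S$-module $M$, put $\beta_i(M)=\dim_k\Tor_i^S(M,k)$.

\begin{theorem}\label{thm:criterion}
Fix $d\geq3$ and an algebra $B$ satisfying \eqref{eq:hypothesis}. There are
integers $K,Q\geq1$ and a real number $\varepsilon>0$ with the following
property. Let $R$ be a finite $S$-algebra such that, for every
$h\in\Gamma_K$, the map $A\to R/\mm^QR$ induced by $\iota_h$ extends to a
ring homomorphism $B\to R/\mm^QR$. Then every finite $R$-module $M$
satisfies
\begin{equation}\label{eq:main-bound}
 \beta_{d-2}(M)+\beta_{d-1}(M)+\beta_d(M)
 \ \geq\ \varepsilon\sum_{i=0}^d\beta_i(M).
\end{equation}
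In particular, $\depth_SM\leq2$ if $M\neq0$.
\end{theorem}

The criterion shows that such rings are cofinal among the finite extensions
of a given domain.

\begin{corollary}\label{cor:cofinal}
Let $T$ be a complete local domain.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $T$ contains $\Q$, it has a finite extension domain over which
every nonzero finite module has depth at most $2$.
\item If $T$ has mixed characteristic, it has a finite extension domain over
which every faithful finite module has depth at most $3$.
\end{enumerate}
\end{corollary}

There is also a projective counterpart.

\begin{corollary}\label{cor:projective}
For every $m\geq2$ there is a normal complex projective variety $X$ of
dimension $m$, with an ample globally generated line bundle $\OO_X(1)$,
such that every coherent sheaf $V$ on $X$ with positive-dimensional support
has $H^1(X,V(j))\neq0$ for some $j\in\Z$.
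\end{corollary}

\begin{remark}
The number $\beta_i(M)$ is the $k$-dimension of the $i$-th Koszul homology
of $X_1,\ldots,X_d$ on $M$. Inequality \eqref{eq:main-bound} therefore
excludes depth three asymptotically as well: the top three Koszul homology
modules always make up a fixed fraction of the total. In particular, the
rings of Theorem~\ref{thm:main} have no lim Cohen--Macaulay sequence in the
sense of \cite{BHM}.
\end{remark}

\subsection*{Outline of the argument}
The three-dimensional input is that, for a fixed $t$, no $B$-module is close
to being free over $A/\nn^t$. This was discovered by Anghel and Chindea
\cite[Theorem D]{AC2}. Sections~\ref{sec:slopes} and \ref{sec:finite-order}
give a short proof in the generality we need.

If $M$ has depth at least three, then $x,y,z$ is a regular sequence on $M$
in general coordinates. This does not contradict the input directly, for
two reasons. The algebra $B$ acts for only finitely many choices of
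coordinates, and all of them may be special for $M$. Moreover, one has to
pass to Artinian quotients of bounded order, and these need not inherit any
freeness from $M$.

Section~\ref{sec:general} treats the first difficulty. The ranks that occur
cannot drop by much at every point of a large grid, so the numerical
consequences of the $B$-action hold in general coordinates, up to a small
error. Combining them with generic flatness, we find that the total Koszul
homology of
\[
 x,\ y,\ z,\ w_1^N,\ldots,w_e^N
\]
on $M$ is at most $C\sum_i\beta_i(M)$ over an arbitrarily long range of
exponents $N$. The constant $C$ does not depend on the range.

Section~\ref{sec:koszul} shows that a complex with this boundedness property
behaves as if its homology had finite length. In
Section~\ref{sec:main-proof} we use this to run an approximate form of the
acyclicity argument of Peskine and Szpiro \cite{PS}. It yields an Artinian
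quotient of $M$ that is almost free over $A/\nn^t$, which settles the second
difficulty and gives a contradiction. The rings are constructed in
Section~\ref{sec:rings}.

\subsection*{Conventions}
Rings are commutative and Noetherian, and \emph{finite} means finitely
generated as a module. Complexes are indexed homologically, and $H(G)$
denotes the direct sum of the homology modules of a complex $G$. The
dimension of a vector space and the rank of a linear map are taken over
$k$. We fix homogeneous $A$-module generators $g_1=1,g_2,\ldots,g_m$ of
$B$, of degrees $c_i$. We also fix an integer $c\geq1$ such that
$2c_i\leq c$ for all $i$ and the $A$-linear relations among the $g_i$ are
generated in degrees at most $c$.

\section{Slopes and discriminants on the plane}\label{sec:slopes}

In this section $k$ is algebraically closed. For a coherent sheaf $G$ on
$\PP^2$ and a real number $\lambda$, put
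\[
 q_\lambda(G)=2\ch_2(G)-2\lambda\deg G+\lambda^2\rk G.
\]
This quantity is additive in exact sequences. If $G$ has positive rank and
slope $\mu=\deg G/\rk G$, then
$q_\lambda(G)=q_\mu(G)+(\lambda-\mu)^2\rk G$. Riemann--Roch reads
\begin{equation}\label{eq:RR}
 2\chi(G(s))=q_{-s-3/2}(G)-\tfrac14\rk G.
\end{equation}

The \emph{slopes} of $G$ are the Harder--Narasimhan slopes of $G$ modulo
torsion. Let $G^{>u}\subset G$ be the preimage of the part of slopes
greater than $u$, and put $G^{(u,v]}=G^{>u}/G^{>v}$. If $G$ is torsion-free,
with Harder--Narasimhan factors $G_j$ of ranks $r_j$ and slopes $\mu_j$,
set
\[
 \Delta(G)=-\sum_jq_{\mu_j}(G_j)=\sum_jr_j\mu_j^2-2\ch_2(G).
\]
Bogomolov's inequality \cite[Theorem 3.4.1]{HL} says that
$2\ch_2\leq c_1^2/r$ for a slope-semistable torsion-free sheaf of rank $r$
on a smooth projective surface in characteristic zero. Hence each factor
contributes a nonnegative amount to $\Delta(G)$, and
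\begin{equation}\label{eq:q-bound}
 q_\lambda(G)=\sum_jr_j(\mu_j-\lambda)^2-\Delta(G)
 \leq\sum_jr_j(\mu_j-\lambda)^2.
\end{equation}
Also $\Delta$ is additive on direct sums and vanishes on sums of line
bundles.

The first lemma is a form of the polygon comparison used in
\cite[Lemma 2.4]{Anghel2} and \cite[Section 2]{AC1}.

\begin{lemma}\label{lem:polygon}
Let $0=E_0\subset E_1\subset\cdots\subset E_s=E$ be a filtration of a
torsion-free sheaf on $\PP^2$, and let $\lambda_1\geq\cdots\geq\lambda_s$.
Then
\[
 \sum_iq_{\lambda_i}(E_i/E_{i-1})\geq-\Delta(E).
\]
\end{lemma}

\begin{proof}
On $[0,\rk E]$, let $\varphi$ be the nonincreasing step function that lists
the slopes of $E$ with their ranks. Let $\lambda$ be the step function equal
to $\lambda_i$ between $\rk E_{i-1}$ and $\rk E_i$. Subsheaves lie below the
Harder--Narasimhan polygon, so $\deg E_i\leq\int_0^{\rk E_i}\varphi$, with
equality for $i=s$. Summation by parts gives
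$\sum_i\lambda_i\deg(E_i/E_{i-1})\leq\int\lambda\varphi$. The sum in the
statement is therefore at least
\[
 2\ch_2(E)-\int(2\lambda\varphi-\lambda^2)
 \geq2\ch_2(E)-\int\varphi^2=-\Delta(E).\qedhere
\]
\end{proof}

We measure the slope of a sheaf $V$ on $Y$ by that of $f_*V$. This is an
increasing affine function of the usual $H$-slope, so it defines the same
semistable sheaves. The notation $V^{>u}$ refers to this normalization. Put
\[
 \gamma=\frac{\sigma-\delta}{4\delta}>0.
\]

\begin{lemma}\label{lem:direct-image}
Let $V$ be a semistable torsion-free sheaf on $Y$ of slope $\mu$. Then all
slopes of $f_*V$ lie in $[\mu-c,\mu+c]$, and
$q_\mu(f_*V)\leq-\gamma\rk f_*V$.
\end{lemma}

\begin{proof}
The sheaf $f_*\OO_Y$ is a quotient of $\bigoplus_i\OO(-c_i)$. Let $E$ be the
first Harder--Narasimhan factor of $f_*V$. The $\OO_Y$-submodule generated
by $E$ is a quotient of $\bigoplus_iE(-c_i)$, so its slope is at least
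$\mu(E)-c$. Semistability gives $\mu(E)\leq\mu+c$. If $E'$ is the last
factor, adjunction gives a nonzero $\OO_Y$-linear map from $V$ to
$\mathcal Hom(f_*\OO_Y,E')\subset\bigoplus_iE'(c_i)$. Hence
$\mu\leq\mu(E')+c$.

Let $r=\rk V$ and $\nu=c_1(V)/r$. Riemann--Roch and Bogomolov's inequality
on $Y$ bound the Hilbert polynomial, for all real $s$, by
\[
 \frac{2\chi(V(sH))}{r}\leq\Bigl(\nu+sH-\frac{K_Y}2\Bigr)^2-\frac\sigma4.
\]
Choose $s$ so that the class in parentheses is orthogonal to $H$. Its square
is then nonpositive by the Hodge index theorem. Since $q_\mu$ is the minimum
of the $q_\lambda$, equation \eqref{eq:RR} gives
$q_\mu(f_*V)\leq(\delta-\sigma)r/4=-\gamma\delta r$.
\end{proof}

\begin{proposition}[A window of slopes]\label{prop:window}
Let $V$ be a coherent sheaf on $Y$, let $G=f_*V$, and let $u>2c$. Then
\[
 \gamma\rk G^{(u+c,\,2u-c]}\leq
 c^2\bigl(\rk G^{(u-c,\,u+c]}+\rk G^{(2u-c,\,2u+c]}\bigr)
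 +\Delta\bigl(G^{(u-c,\,2u+c]}\bigr).
\]
\end{proposition}

\begin{proof}
Let $v$ be real. By Lemma~\ref{lem:direct-image}, the slopes of $f_*V^{>v}$
exceed $v-c$, and $f_*(V/V^{>v})$ is torsion-free with slopes at most $v+c$.
Therefore
\begin{equation}\label{eq:sandwich}
 G^{>v+c}\subset f_*V^{>v}\subset G^{>v-c}.
\end{equation}
Filter $G^{(u-c,\,2u+c]}$ by means of the chain
\[
 G^{>2u+c}\subset f_*V^{>2u}\subset f_*V^{>u}\subset G^{>u-c},
\]
and refine the middle step by the Harder--Narasimhan filtration of $V$.

The first quotient $E'$ is a subsheaf of $G^{(2u-c,\,2u+c]}$ and a quotient
of $f_*V^{>2u}$. It is thus torsion-free with slopes within $c$ of $2u$.
The last quotient $E''$ is a quotient of $G^{(u-c,\,u+c]}$ and a subsheaf of
$f_*(V/V^{>u})$. It is torsion-free with slopes within $c$ of $u$. By
\eqref{eq:q-bound},
\[
 q_{2u}(E')\leq c^2\rk G^{(2u-c,\,2u+c]},\qquad
 q_u(E'')\leq c^2\rk G^{(u-c,\,u+c]}.
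\]
The remaining quotients are direct images of semistable sheaves, with
decreasing slopes in $(u,2u]$. By \eqref{eq:sandwich} their total rank is at
least $\rk G^{(u+c,\,2u-c]}$. Apply Lemma~\ref{lem:polygon}, taking for the
$\lambda_i$ first $2u$, then these slopes, and finally $u$.
Lemma~\ref{lem:direct-image} bounds the middle terms and gives the result.
\end{proof}

\begin{lemma}\label{lem:presented}
Let $G$ be the sheaf of a finite graded $A$-module with generators and
relations in degrees at most $c$. Let $\mu_j$ be its slopes and $r_j$ the
corresponding ranks. Then $\mu_j\geq-c$, and for every $v\geq0$,
\[
 \Delta(G/G^{>v})\leq\sum_{\mu_j\leq v}r_j(\mu_j+c+2)^2.
\]
\end{lemma}

\begin{proof}
Write $G=P/J$, where $P$ is a sum of line bundles and $P(c)$ and $J(c)$ are
globally generated. This gives the bound on the slopes. It also gives
$H^2(J(c))=0$, and hence $H^1(G(c))=0$. By Serre duality
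$H^2(G^{>v}(c))=0$. It follows that $H^1((G/G^{>v})(c))=0$, so this twist
has nonnegative Euler characteristic. Now use \eqref{eq:RR} and the
equality in \eqref{eq:q-bound}.
\end{proof}

\section{An obstruction at finite order}\label{sec:finite-order}

For full section rings over $\C$, the next statement is
\cite[Theorem D]{AC2}. We follow that paper in homogenizing the matrices of
the action, and then conclude by Proposition~\ref{prop:window}.

\begin{proposition}\label{prop:finite-order}
There are an integer $t\geq1$ and a real number $0<\theta<1$ such that, with
$L=\dim A/\nn^t$, every finite $B$-module $E$ annihilated by $\nn^t$
satisfies
\begin{equation}\label{eq:finite-order}
 \dim E\leq(1-\theta)L\dim E/\nn E.
\end{equation}
\end{proposition}

Extending scalars, we may assume that $k$ is algebraically closed. We first
turn a module that violates \eqref{eq:finite-order} into a graded module with
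a long free summand.

\begin{lemma}\label{lem:homogenize}
Let $n>c$ be an integer, and put $t=n+c$ and $\theta=(nL)^{-2}$. Suppose that
$E$ violates \eqref{eq:finite-order}, and let $b=\dim E/\nn E$. Then there is
a finite graded $B$-module $M$ which decomposes over $A$ as
\[
 M=P\oplus M',\qquad P=\bigoplus_{a=0}^{n-1}A(a)^{b'},\qquad
 \frac b2\leq b'\leq b.
\]
The module $M'$ has generators and relations in degrees at most $c$. It is
generated by
\begin{enumerate}[label=\textup{(\roman*)}]
\item elements of degree at most $-n$,
\item at most $b/n$ elements with degrees in $(-n,0]$, and
\item at most $mcb$ elements with degrees in $(-c,c]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a surjection $\varphi:(A/\nn^t)^b\to E$. Its kernel has dimension
less than $\theta Lb$. Expand the elements of the kernel in the monomials
of degree less than $t$, and let $U\subset k^b$ be the span of all their
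coefficient vectors. Then $\dim U\leq\theta L^2b=b/n^2$. Choose a
complement $U'$ of $U$, and put $b'=\dim U'$.

Lift multiplication by $g_i$ on $E$ to a $b\times b$ matrix $T_i$ over $A$,
with $T_1$ the identity. Consider the generating homogeneous linear
relations $\sum_ia_ig_i=0$ and the homogeneous multiplication rules
$g_ig_j-\sum_la_{ijl}g_l=0$. If $\rho$ is one of these relations, then
$\deg\rho\leq c$, and modulo $\nn^t$ the columns of $\rho(T)$ lie in
$\ker\varphi$. Thus the coefficients of $\rho(T)$ in degrees less than $t$
have image in $U$.

Let $\Omega=A^b[\zeta,\zeta^{-1}]$, where $\deg\zeta=1$. This is a graded
free $A$-module, generated by the elements $v\zeta^j$ with $v\in k^b$ and
$j\in\Z$. Let $\Omega_{\leq s}$ be the summand generated by those with
$j\leq s$. Let $P$ be the summand generated by those with $v\in U'$ and
$-n<j\leq0$, and let $\pi:\Omega\to P$ be the projection defined by
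$k^b=U\oplus U'$. The operator
\[
 \widetilde T_i=\zeta^{c_i}T_i(x/\zeta,y/\zeta,z/\zeta)
\]
is homogeneous of degree $c_i$ and maps $\Omega_{\leq s}$ into
$\Omega_{\leq s+c}$. For a relation $\rho$ as above, $\rho(\widetilde T)$ is
obtained from $\rho(T)$ by the same substitution and multiplication by
$\zeta^{\deg\rho}$. Its terms of order less than $t$ in $x,y,z$ have
coefficients with image in $U$. Its other terms map $\Omega_{\leq0}$ into
$\Omega_{\leq c-t}=\Omega_{\leq-n}$. Hence
\begin{equation}\label{eq:relations}
 \pi\rho(\widetilde T)=0\quad\text{on }\Omega_{\leq0}.
\end{equation}

Let $M$ be the quotient of $B\otimes_A\Omega_{\leq0}$ by the $B$-submodule
generated by
\[
 g_i\otimes v\zeta^j-1\otimes\widetilde T_i(v\zeta^j)\quad(j\leq-c),
 \qquad 1\otimes v\zeta^j\quad(j\leq-n-c).
\]
This finite graded module has generators and relations over $B$ in degrees
at most $0$. Over $A$ it therefore has generators and relations in degrees
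at most $c$.

By \eqref{eq:relations} for the linear relations, the rule
$g_i\otimes\omega\mapsto\pi\widetilde T_i\omega$ defines an $A$-linear map
$B\otimes_A\Omega_{\leq0}\to P$. It kills the $B$-multiples of the first
family of relations by \eqref{eq:relations} for the multiplication rules. It
kills those of the second family because
$\widetilde T_i\Omega_{\leq-n-c}\subset\Omega_{\leq-n}$. We obtain a map
$M\to P$ which is a left inverse of $\omega\mapsto1\otimes\omega$. Thus
$M=P\oplus M'$.

Finally, $M$ is generated over $A$ by the elements $1\otimes v\zeta^j$ and
by the elements $g_i\otimes v\zeta^j$ with $-c<j\leq0$. The latter give
(iii). Modulo $P$, the former are needed only if $j\leq-n$ or $v\in U$,
which gives (i) and (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite-order}]
We show that the module of Lemma~\ref{lem:homogenize} cannot exist for a
suitable $n$ depending only on $B$. Let $G$ and $G'$ be the sheaves of $M$
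and $M'$ on $\PP^2$. Let $\mu_j$ and $r_j$ be the slopes and ranks of $G'$,
and put $\xi_j=\mu_j+c+2\geq2$. We claim that
\begin{equation}\label{eq:first-moment}
 \sum_{\mu_j\leq n-1}r_j\xi_j\leq C_1b,
\end{equation}
where $C_1>0$ depends only on $m$ and $c$.

Let $G''$ be the quotient of $G'$ by the generators in (i). It is a quotient
of a sum of line bundles of rank at most $(mc+1)b$ and degree at most
$(mc^2+1)b$. The kernel becomes globally generated after twisting by $c$,
so its degree is at least $-c(mc+1)b$. Hence the rank and degree of $G''$
are at most a constant times $b$. The generators in (i) map into
$G'^{>n-1}$. Thus $G'/G'^{>n-1}$ is the quotient of $G''$ by an image of
$G'^{>n-1}$, and that image has nonnegative degree. This proves
\eqref{eq:first-moment}.

Choose integers $J$ and $u_0$ with
\[
 J>48C_1/\gamma,\qquad u_0\geq4c,\qquad \gamma u_0>16c^2(2c+C_1),
\]
and put $n=2^{J+1}u_0$. Let $u$ run through the $J$ numbers $2^iu_0$ with
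$0\leq i<J$. If $\mu_j\leq2u+c$, then $\mu_j\leq n-1$ and $u\geq\xi_j/3$.
For fixed $j$, the sum of $1/u$ over these $u$ is at most $6/\xi_j$.
Therefore
\[
 \sum_u\frac1u\sum_{\mu_j\leq2u+c}r_j\xi_j^2\leq6C_1b.
\]
Fix a value of $u$ whose term is at most $6C_1b/J$. The free summand $P$
contributes nothing to $\Delta$, so Lemma~\ref{lem:presented} gives
\[
 \Delta\bigl(G^{(u-c,\,2u+c]}\bigr)\leq\frac{6C_1ub}J\leq\frac{\gamma ub}8.
\]
The same summand gives $\rk G^{(u+c,\,2u-c]}\geq(u-2c)b'\geq ub/4$. By
\eqref{eq:first-moment}, each of $G^{(u-c,\,u+c]}$ and $G^{(2u-c,\,2u+c]}$
has rank at most $(2c+C_1)b$. Since $M$ is a $B$-module,
Proposition~\ref{prop:window} applies to $G$ and yields
\[
 \frac{\gamma ub}4\leq2c^2(2c+C_1)b+\frac{\gamma ub}8.
\]
As $b>0$, this contradicts the choice of $u_0$.
\end{proof}

The constants $t$, $L$ and $\theta$ of Proposition~\ref{prop:finite-order}
are fixed from now on.

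\section{Passage to general coordinates}\label{sec:general}

Fix a real number $0<\eta\leq1$ and an integer $N_{\max}\geq1$, to be
specified in Section~\ref{sec:main-proof}. Put $Q=t+eN_{\max}$. Throughout
this section $\bN=(N_1,\ldots,N_e)$ ranges over $\{1,\ldots,N_{\max}\}^e$.
For $s\in\{1,t\}$, use the coordinates \eqref{eq:coordinates} to define
\[
 \Lambda_h(s,\bN)=S\big/\bigl(\nn^sS+(w_1^{N_1},\ldots,w_e^{N_e})\bigr).
\]
These rings are annihilated by $\mm^Q$.

Let $M$ be a finite $S$-module, let $F$ be its minimal free resolution, and
let $\beta$ be the total rank of $F$. In the monomial basis, the
differentials of $F\otimes\Lambda_h(s,\bN)$ are matrices whose entries are
polynomials of degree less than $Q$ in the entries of $h$. Call $h$
\emph{general} if each of these finitely many matrices has the largest
possible rank at $h$. This is a nonempty open condition, which depends on
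$M$. For general $h$, every homology group of every one of these complexes
has the least possible dimension. Put
\[
 \tau_h(s,\bN)=\dim H\bigl(F\otimes\Lambda_h(s,\bN)\bigr),\qquad
 \alpha_h(s,\bN)=\dim M\otimes\Lambda_h(s,\bN).
\]
We omit the subscript when $h$ is general.

\begin{lemma}[A nearly general grid point]\label{lem:grid}
There is an integer $K$, depending only on $d,t,\eta,N_{\max}$, such that
for every $M$ some $h_0\in\Gamma_K$ satisfies
\[
 \tau_{h_0}(1,\bN)\leq\tau(1,\bN)+\eta\beta,\qquad
 \alpha_{h_0}(1,\bN)\leq\alpha(1,\bN)+\eta\beta
 \qquad\text{for all }\bN.
\]
\end{lemma}

\begin{proof}
We use the Schwartz--Zippel lemma with multiplicities \cite{DKSS}: the
average order of vanishing of a nonzero polynomial of degree $D$ on a grid
with $K$ points in each direction is at most $D/K$.

Let $\Phi(h)$ be the direct sum of the differentials of all the complexes
$F\otimes\Lambda_h(1,\bN)$. Its generic rank $r$ is at most
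$N_{\max}^{2e}\beta$. Choose an integer $K>2(Q+d)N_{\max}^{2e}/\eta$. If
$r=0$, any element of $\Gamma_K$ will do. Otherwise let $p(h)$ be a nonzero
minor of size $r$. The polynomial $p(h)\det(h)^r$ has degree at most
$(Q+d)r$. At some grid point $h_0$ its order of vanishing is at most
$(Q+d)r/K<r$, and so $h_0$ is invertible. The order of vanishing of $p$ at
$h_0$ is at least $r-\rk\Phi(h_0)$. Hence
\[
 r-\rk\Phi(h_0)\leq(Q+d)r/K\leq\eta\beta/2.
\]
Twice the left side is the sum of the amounts by which the dimensions of the
homology groups at $h_0$ exceed their general values.
\end{proof}

For the rest of this section, $R$ satisfies the hypothesis of
Theorem~\ref{thm:criterion} for these values of $K$ and $Q$, and $M$ is a
finite $R$-module.

\begin{lemma}\label{lem:transfer}
For every $\bN$ one has
\begin{align}
 \alpha(t,\bN)&\leq(1-\theta)L\bigl(\alpha(1,\bN)+\eta\beta\bigr),
 \label{eq:transfer-zero}\\
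 \tau(t,\bN)&\leq(L-\theta/4)\bigl(\tau(1,\bN)+\eta\beta\bigr).
 \label{eq:transfer-total}
\end{align}
\end{lemma}

\begin{proof}
Work in the coordinates $h_0$ of Lemma~\ref{lem:grid}. Each
$\Tor_i^S(M,\Lambda_{h_0}(t,\bN))$ is an $R/\mm^QR$-module. It is therefore
a $B$-module annihilated by $\nn^t$.
Proposition~\ref{prop:finite-order} for $i=0$ gives
$\alpha_{h_0}(t,\bN)\leq(1-\theta)L\alpha_{h_0}(1,\bN)$. Together with
Lemma~\ref{lem:grid} and $\alpha\leq\alpha_{h_0}$, this proves
\eqref{eq:transfer-zero}.

Put $\rho=\tau_{h_0}(1,\bN)$. Over $k[[x,y,z]]$, the complex
$F/(w_1^{N_1},\ldots,w_e^{N_e})F$ is homotopy equivalent to a minimal free
complex of total rank $\rho$. Thus $E=H(F\otimes\Lambda_{h_0}(t,\bN))$ is a
quotient of a submodule $Z\subset(A/\nn^t)^\rho$. The colength of $Z$ is at
most $s=L\rho-\dim E$. Since $\dim\Tor_1^A(k,k)=3$, the module $Z$, and
hence $E$, needs at most $\rho+3s$ generators over $A$.
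Proposition~\ref{prop:finite-order} applied to $E$ gives
\[
 L\rho-s\leq(1-\theta)L(\rho+3s).
\]
Hence $s\geq\theta\rho/4$. This says that
$\tau_{h_0}(t,\bN)\leq(L-\theta/4)\rho$, and \eqref{eq:transfer-total}
follows as before.
\end{proof}

The next inequality goes in the opposite direction. It does not involve
$B$.

\begin{lemma}[Generic flatness]\label{lem:flatness}
Let $\bN'$ be obtained from $\bN$ by replacing one entry $N_j$ by $1$. Then
\[
 \tau(t,\bN)\geq L\,\tau(1,\bN)-2tL\,\tau(1,\bN').
\]
\end{lemma}

\begin{proof}
Use general coordinates $h$, and write $w=w_j$ and $N=N_j$. Let $G$ be the
reduction of $F$ modulo the $w_i^{N_i}$ with $i\neq j$. It is a complex of
finite free $k[[x,y,z,w]]$-modules, and its minimal model has total rank
$\tau(1,\bN')$. Consider the homomorphism
\[
 \Lambda=\frac{k[x,y,z,w]}{\nn^t+(w^N)}\longrightarrow
 \Lambda'=\frac{k[a_1,a_2,a_3,w]}{(a_1,a_2,a_3)^t+(w^N)},\qquad
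 (x,y,z)\longmapsto(a_1w,a_2w,a_3w).
\]
On the $k[w]$-summand belonging to a monomial of degree $i<t$ in $x,y,z$,
it is multiplication by $w^i$. Its kernel and cokernel therefore have
dimension at most $tL$. Tensoring with the minimal model of $G$ gives
\[
 \tau(t,\bN)=\dim H(G\otimes\Lambda)
 \geq\dim H(G\otimes\Lambda')-2tL\,\tau(1,\bN').
\]

Let $u(a)$ be the unipotent matrix that adds $(a_1w,a_2w,a_3w)$ to
$(x,y,z)$. The complexes $F\otimes\Lambda_{hu(a)}(1,\bN)$ are the fibres of
a complex of finite free $k[a_1,a_2,a_3]$-modules. Its reduction modulo
$(a_1,a_2,a_3)^t$ is $G\otimes\Lambda'$. Since $h$ is general, its
differentials have constant rank near $a=0$. Near that point the complex is
therefore split, with free homology of total rank $\tau(1,\bN)$. Hence
$\dim H(G\otimes\Lambda')=L\,\tau(1,\bN)$.
\end{proof}

\begin{proposition}[Bounded Koszul homology]\label{prop:bounded}
For every $\bN$,
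\[
 \tau(1,\bN)\leq C\beta,\qquad\text{where }
 C=\Bigl(\frac{4L(2t+1)}\theta\Bigr)^e.
\]
\end{proposition}

\begin{proof}
Inequality \eqref{eq:transfer-total} and Lemma~\ref{lem:flatness} give
\[
 \frac\theta4\,\tau(1,\bN)\leq L\beta+2tL\,\tau(1,\bN').
\]
When all entries of $\bN$ are $1$, minimality of $F$ gives
$\tau(1,\bN)=\beta$. Use induction on the number of entries different
from $1$.
\end{proof}

The constant $C$ is independent of $\eta$ and $N_{\max}$. This is what
allows us to choose those two parameters in terms of $C$.

\section{Complexes with bounded Koszul homology}\label{sec:koszul}

Let $W=k[[w_1,\ldots,w_e]]$, and let $G$ be a bounded complex of finite free
$W$-modules. Put $G_N=G/(w_1^N,\ldots,w_e^N)G$. We compute its homology as
that of $G\otimes K(w_1^N)\otimes\cdots\otimes K(w_e^N)$, where $K(a)$ is
the Koszul complex of $a$, in degrees $1$ and $0$.

In one variable there are three chain maps:
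\begin{align*}
 p&:K(w^{N'})\to K(w^N),&&\text{the identity in degree $0$, for }N\leq N',\\
 i&:K(w^N)\to K(w^{N'}),&&\text{the identity in degree $1$, for }N\leq N',\\
 \partial&:K(w^N)\to K(w^{N'})[1],&&\text{the identity from degree $1$ to
 degree $0$, for all }N,N'.
\end{align*}
We use the same letters for the maps that their $e$-fold tensor products
induce on homology. Thus $p$ is induced by the projection $G_{N'}\to G_N$,
and $i$ by the injection $G_N\to G_{N'}$ given by
$(w_1\cdots w_e)^{N'-N}$. The map $\partial$ lowers the homological degree
by $e$. All three maps are natural in $G$.

\begin{proposition}\label{prop:comparison}
Let $N'\geq2N$, and put $\kappa=2e(N/N')\dim H(G_{N'})$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The maps $p,\partial:H(G_{N'})\to H(G_N)$ satisfy
$\rk p\leq\rk\partial+\kappa$.
\item For every subspace $Z\subset H(G_N)$, the maps
$i,\partial:H(G_N)\to H(G_{N'})$ satisfy
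\[
 \dim(Z\cap\ker\partial)\leq\dim(Z\cap\ker i)+\kappa.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
First let $e=1$. In the derived category, $G$ is a direct sum of shifted
cyclic $k[[w]]$-modules. Call a summand $E=k[[w]]/(w^l)$ \emph{short} if
$l\leq N'-N$. For such a summand, both $p$ and $\partial$ in (a) have image
$H_0(w^N;E)$. Both $i$ and $\partial$ in (b) have kernel $H_0(w^N;E)$.

Every other summand, whether free or not, contributes at least $N'$ to
$\dim H(G_{N'})$ and at most $2N$ to $\dim H(G_N)$. Together these summands
contribute at most $\kappa_1=2(N/N')\dim H(G_{N'})$ to $\dim H(G_N)$.
Consequently a subspace of codimension at most $\kappa_1$ in the image of
$p$ lies in the image of $\partial$. Likewise, a subspace of codimension at
most $\kappa_1$ in the kernel of $\partial$ lies in the kernel of $i$.

For general $e$, change the maps one variable at a time. At the $j$-th step,
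apply the preceding paragraph to the reduction of $G$ modulo the $w_l^{N'}$
with $l\neq j$, regarded as a complex over $k[[w_j]]$. In (a), the maps
\[
 \partial^{\otimes(j-1)}\otimes p\otimes p^{\otimes(e-j)}
 \quad\text{and}\quad
 \partial^{\otimes(j-1)}\otimes\partial\otimes p^{\otimes(e-j)}
\]
are, up to signs, the one-variable maps followed by a common map. The rank
of the first is therefore at most that of the second plus $\kappa_1$. In
(b), the corresponding two maps, with $i$ in place of $p$, are a common map
followed by the one-variable maps. The dimension of the kernel on $Z$
therefore grows by at most $\kappa_1$. There are $e$ steps, and
$\kappa=e\kappa_1$.
\end{proof}

\begin{lemma}\label{lem:persistent}
Let $1\leq N_0\leq N_1\leq\cdots\leq N_{2^e}$. For some $l<2^e$, the map
$p:H(G_{N_{l+1}})\to H(G_{N_l})$ has rank at least $2^{-e}\dim H(G_1)$.
\end{lemma}

\begin{proof}
Suppose that two maps of complexes $X\to X'\to X''$ each have rank at most
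$r$ on homology. Then their composite, tensored with $K(w)$, has rank at
most $2r$ on homology. Indeed, by the exact sequence
$H(X')\to H(X'\otimes K(w))\to H(X')$, a subspace of codimension at most $r$
in $H(X\otimes K(w))$ maps into the image of $H(X')$. That image maps onto
a space of dimension at most $r$ in $H(X''\otimes K(w))$.

Let $r$ be the largest of the ranks in the statement. Using this observation
once for each variable, we see that $G_{N_{2^e}}\to G_{N_0}$ has rank at most
$2^er$ on homology after tensoring with
$K(w_1)\otimes\cdots\otimes K(w_e)\simeq k$. After this tensoring the
differentials of all the $K(w_j^N)$ vanish, and $p$ is the identity on the
summand $H(G_1)$ of Koszul degree zero. Hence $\dim H(G_1)\leq2^er$.
\end{proof}

\section{Proof of the criterion}\label{sec:main-proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $C$ be the constant of Proposition~\ref{prop:bounded}. Put
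\[
 \eta=\frac\theta{10\cdot2^e},\qquad l_{\max}=2^e+2\lceil C/\eta\rceil.
\]
Choose an integer $\lambda\geq2$ with $2eLC/\lambda\leq\eta$. Set
$N_l=\lambda^l$ and $N_{\max}=N_{l_{\max}}$. Take $Q$ and $K$ as in
Section~\ref{sec:general}, and put $\varepsilon=\eta/(LN_{\max}^e)$. All
these numbers depend only on $B$ and $d$.

Suppose that a finite $R$-module $M$ violates \eqref{eq:main-bound}. Let $F$
be its minimal $S$-free resolution, of total rank $\beta>0$. Since
$e=d-3$, the terms of $F$ in degrees greater than $e$ have total rank less
than $\varepsilon\beta$. For every $S$-module $\Lambda$ of length at most
$LN_{\max}^e$ we therefore have
\begin{equation}\label{eq:high-degrees}
 \dim H_{>e}(F\otimes\Lambda)\leq\eta\beta.
\end{equation}
For a submodule $\Lambda'\subset\Lambda$, applying this to
$\Lambda/\Lambda'$ gives
\begin{equation}\label{eq:left-exact}
 \dim\ker\bigl(H_e(F\otimes\Lambda')\to H_e(F\otimes\Lambda)\bigr)
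 \leq\eta\beta.
\end{equation}

Fix general coordinates. If $E$ is a subquotient of $A/\nn^t$, then
$F\otimes_AE$ is a complex of finite free $W$-modules. Write $H_i(E,N)$ for
the homology of $(F\otimes_AE)_N$. Filtering $E$ by copies of $k$ and using
Proposition~\ref{prop:bounded}, we see that this homology has total
dimension at most $LC\beta$ for $N\leq N_{\max}$. Hence
Proposition~\ref{prop:comparison} applies to each pair $(N_l,N_{l+1})$ with
$l<l_{\max}$, with $\kappa\leq\eta\beta$.

\smallskip\noindent\emph{Step 1: the choice of exponents.}
Put $a_l=\dim H_0(k,N_l)$, and let $p_l$ be the rank of
$p:H(k,N_{l+1})\to H(k,N_l)$. This map is surjective in degree zero, so
$a_l\leq p_l$. The corresponding map $\partial$ vanishes in degrees below
$e$ and sends $H_e$ to $H_0$. Proposition~\ref{prop:comparison}(a) and
\eqref{eq:high-degrees} thus give
\begin{equation}\label{eq:top-bottom}
 a_l\leq p_l\leq\min\{a_l,\ \dim H_e(k,N_{l+1})\}+2\eta\beta.
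\end{equation}
The sequence $a_l$ is nondecreasing, and $\dim H(k,1)=\beta$. By
Lemma~\ref{lem:persistent} and \eqref{eq:top-bottom},
\begin{equation}\label{eq:lower}
 a_l\geq(2^{-e}-2\eta)\beta\qquad(2^e\leq l\leq l_{\max}).
\end{equation}
Since also $a_l\leq C\beta$, there is an $l$ with $2^e\leq l\leq l_{\max}-2$
and $a_{l+2}\leq a_l+\eta\beta$. Put
\[
 N=N_{l+1},\qquad N'=N_{l+2},\qquad a=a_{l+2}.
\]
Then \eqref{eq:top-bottom} gives
\begin{equation}\label{eq:top-large}
 \dim H_e(k,N)\geq a-3\eta\beta.
\end{equation}

\smallskip\noindent\emph{Step 2: an almost free quotient.}
For $0\leq j<t$, put $E=A/\nn^{j+1}$ and $E'=\nn^j/\nn^{j+1}\simeq k^{r_j}$.
Consider the composite
\begin{equation}\label{eq:composite}
 H_e(E',N)\longrightarrow H_e(E,N)\xrightarrow{\ \partial\ }H_0(E,N').
\end{equation}
By \eqref{eq:left-exact}, the first map has kernel of dimension at most
$\eta\beta$, and so does $i:H_e(E,N)\to H_e(E,N')$. By
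Proposition~\ref{prop:comparison}(b), the second map in \eqref{eq:composite}
then has kernel of dimension at most $2\eta\beta$. In view of
\eqref{eq:top-large}, the composite has rank at least
\[
 r_j(a-3\eta\beta)-3\eta\beta\geq r_j(a-6\eta\beta).
\]
By naturality of $\partial$, it factors through $H_0(E',N')$. Its image
therefore lies in the kernel of the surjection
$H_0(A/\nn^{j+1},N')\to H_0(A/\nn^j,N')$. Summing over $j$ and using
$\sum_jr_j=L$, we obtain
\[
 \dim H_0(A/\nn^t,N')\geq L(a-6\eta\beta).
\]

\smallskip\noindent\emph{Step 3: the contradiction.}
Inequality \eqref{eq:transfer-zero}, for $\bN=(N',\ldots,N')$, bounds the
same dimension from above by $(1-\theta)L(a+\eta\beta)$. Hence
$\theta a\leq7\eta\beta$. With \eqref{eq:lower} this gives
$2^{-e}\theta\leq9\eta$, contrary to the definition of $\eta$.

This proves \eqref{eq:main-bound}. If $M\neq0$, it follows that
$\pd_SM\geq d-2$, and the Auslander--Buchsbaum formula gives
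$\depth_SM\leq2$.
\end{proof}

\section{Construction of the rings}\label{sec:rings}

\subsection{The polarized surfaces}
Let $k$ be algebraically closed. We use Hirzebruch's surfaces attached to
the complete quadrangle \cite{Hirzebruch}, with the polarization introduced
in \cite[Section 7.2]{Anghel1}. The case $n=6$ below is the example of
\cite{Chen}. We recall the computation.

Let $Z$ be the del Pezzo surface of degree five. Its ten lines form a normal
crossing divisor $D\sim-2K_Z$, and the units on $Z\setminus D$ modulo
constants form a free abelian group of rank five. Adjoining their $n$-th
roots gives a smooth cover $\pi:Y_n\to Z$ of degree $n^5$, ramified with
index $n$ along each line. Thus $K_{Y_n}\equiv-(1-2/n)\pi^*K_Z$. The strata
of $(Z,D)$ of dimensions $2,1,0$ have Euler characteristics $2,-10,15$.
Hence
\[
 K_{Y_n}^2=5n^3(n-2)^2,\qquad c_2(Y_n)=2n^5-10n^4+15n^3.
\]
The twelve pentagons in $D$ are anticanonical divisors with no common point.
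The ratio of the equations of two of them is a unit on $Z\setminus D$, so
their reduced preimages are linearly equivalent. These preimages define an
ample globally generated class $H_n$ with $nH_n\sim-\pi^*K_Z$. By Noether's
formula, the degree and signature are
\begin{equation}\label{eq:numbers}
 \delta_n=5n^3,\qquad
 \sigma_n=\frac{K_{Y_n}^2-2c_2(Y_n)}3=\frac{n^3(n^2-10)}3.
\end{equation}
For $n\geq6$, the section ring of $(Y_n,H_n)$, with three general sections as
$x,y,z$, satisfies \eqref{eq:hypothesis}. It follows that over any field of
characteristic zero an algebra $B$ as in Theorem~\ref{thm:criterion} exists
after a finite extension of scalars.

\subsection{Isolated singularities}
The criterion allows us to change a ring freely in order $Q$ and beyond. To
exploit this, we take $B$ to be a linear section of an isolated singularity
of dimension greater than $d$. The products used for this purpose come from
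\cite[Corollary 5.3]{Anghel2}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $r=d-2$ and $n=4d$. Polarize $Y_n\times\PP^r$ by the sum $H$ of $H_n$
and the hyperplane class. Let $\widetilde B$ be the section ring. It has
dimension $d+1$ and is smooth away from its vertex. General sections
$s_1,\ldots,s_{d+1}$ of $H$ give a finite surjection
$\Spec\widetilde B\to\A^{d+1}$, which is flat away from the origin.

Put $B=\widetilde B/(s_4,\ldots,s_{d+1})$, with $x,y,z$ acting as
$s_1,s_2,s_3$. By Bertini's theorem, $Y=\Proj B$ is a smooth connected
surface. Its degree is $\delta=\binom{r+2}2\delta_n$. From
$3\sigma=2\ch_2(T_Y)$ and the normal bundle sequence we get
\[
 3\sigma=3\sigma_n+(r+1)\binom r2\delta_n-r\binom{r+2}2\delta_n.
\]
Therefore $\sigma-\delta=\sigma_n-(d-1)^2\delta_n$, which is positive by
\eqref{eq:numbers}. Let $K$ and $Q$ be the integers that
Theorem~\ref{thm:criterion} attaches to $B$ and $d$.

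For each $h\in\Gamma_K$ define $\varphi_h:\A^d\to\A^{d+1}$ by
\[
 \varphi_h=\bigl(\iota_h(x),\iota_h(y),\iota_h(z),0,\ldots,0\bigr)
 +(\psi_{h,1},\ldots,\psi_{h,d+1}),
\]
where the $\psi_{h,i}$ are forms of degree $Q$ in $X_1,\ldots,X_d$. Let
$\mathcal X$ be the fibre product over $\A^d$ of the pullbacks of
$\Spec\widetilde B$ along all the $\varphi_h$. It is finite and surjective
over $\A^d$.

Let $\mathcal P$ be the affine space of all choices of the forms. The
evaluation map
\[
 \mathcal P\times(\A^d\setminus\{0\})\longrightarrow
 \prod_{h\in\Gamma_K}\A^{d+1}
\]
is smooth, because at each point of $\A^d\setminus\{0\}$ it is a surjective
affine-linear function on $\mathcal P$. The locus where some $\varphi_h$
vanishes has codimension $d+1$, so it does not dominate $\mathcal P$. Away
from this locus, the total space of the family $\mathcal X$ is smooth over a
product of punctured cones, and hence smooth over $k$. By generic
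smoothness, for a general choice of the forms the part of $\mathcal X$ above
$\A^d\setminus\{0\}$ is smooth over $k$. Fix such a choice.

Let $R$ be the normalization of an irreducible component of
$\mathcal X\times_{\A^d}\Spec S$ that dominates $\Spec S$. It is a domain
finite over $S$, and so a complete normal local domain of dimension $d$ with
residue field $k$. Since $\Spec S\to\A^d$ is a regular morphism, the
punctured spectrum of $R$ is regular.

For each $h\in\Gamma_K$ the construction gives a map $\widetilde B\to R$.
Modulo $\mm^QR$, it kills $s_4,\ldots,s_{d+1}$ and sends $s_1,s_2,s_3$ to
$\iota_h(x),\iota_h(y),\iota_h(z)$. Thus $R$ satisfies the hypothesis of
Theorem~\ref{thm:criterion}. Depth over $R$ equals depth over $S$, which
completes the proof.
\end{proof}

\subsection{Finite extensions and projective varieties}

\begin{proof}[Proof of Corollary~\ref{cor:cofinal}]
(a) We may assume that $d=\dim T\geq3$. By the Cohen structure theorem, $T$
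is finite over a subring $k_0[[X_1,\ldots,X_d]]$. Choose a finite extension
$k$ of $k_0$ over which an algebra $B$ satisfying \eqref{eq:hypothesis} is
defined. Embed $S=k[[X_1,\ldots,X_d]]$ in an algebraic closure of the
fraction field of $T$. Since $A\to B$ is finite and injective, each
$\iota_h$ extends to a map from $B$ to this algebraic closure. Let $R$ be
generated by $T$, $S$ and the images of these maps for $h\in\Gamma_K$. It is
a domain finite over $T$, and Theorem~\ref{thm:criterion} applies to it.

(b) We may assume that $\dim T=d+1$ with $d\geq3$. Now $T$ is finite over
$V_0[[X_1,\ldots,X_d]]$, where $V_0$ is a complete discrete valuation ring
of mixed characteristic $(0,p)$. Choose $B$ over a finite extension $k$ of
the fraction field of $V_0$. Let $V$ be the ring of integers of $k$, and put
$S_0=V[[X_1,\ldots,X_d]]$. Extend the maps $\iota_h$ as in (a). The images
of the $g_i$ are integral over $k[X_1,\ldots,X_d]$, so they become integral
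over $S_0$ after multiplication by a power of $p$. Let $R$ be generated by
$T$, $S_0$ and these multiples.

The ring $S=k[[X_1,\ldots,X_d]]$ is the completion of the localization of
$S_0$ at $(X_1,\ldots,X_d)$, and is flat over $S_0$. The algebra
$R\otimes_{S_0}S$ satisfies the hypothesis of Theorem~\ref{thm:criterion}.
If $M$ is a faithful finite $R$-module, then $M\otimes_{S_0}S\neq0$. Hence
\[
 \pd_{S_0}M\geq\pd_S(M\otimes_{S_0}S)\geq d-2,
\]
and $\depth M\leq(d+1)-(d-2)=3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:projective}]
Take $d=m+1$ and $P=\C[X_1,\ldots,X_d]$. Let $T$ be the tensor product over
$P$ of the graded algebras $B\otimes_{A,\iota_h}P$ for $h\in\Gamma_K$. Let
$X$ be the normalization of a component of $\Proj T$ that dominates $\PP^m$,
polarized by the pullback of $\OO(1)$.

Dividing $V$ by its largest zero-dimensional subsheaf does not change the
groups $H^1(X,V(j))$. After doing so, $M=\bigoplus_jH^0(X,V(j))$ is a
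nonzero finite graded $T$-module of depth at least two.
Theorem~\ref{thm:criterion}, applied to $T\otimes_PS$, shows that its depth
is exactly two. Its second local cohomology module, which is
$\bigoplus_jH^1(X,V(j))$, is therefore nonzero.
\end{proof}

\section{Scope and provenance}\label{sec:scope}

The inequality \eqref{eq:hypothesis}, its use through Bogomolov's
inequality, and the polarized varieties of Section~\ref{sec:rings} are due
to Anghel \cite{Anghel1,Anghel2}, building on Hirzebruch's surfaces. The
case $d=3$ of Theorem~\ref{thm:main} is the counterexample of
\cite{Chen,OpenAI}. The visibility of the obstruction at a fixed finite
order is due to Anghel and Chindea \cite{AC2}. We included a proof of it so
that no recent preprint is needed as an input. The new part of the argument
is Sections~\ref{sec:general}--\ref{sec:main-proof}, together with the
construction of rings that satisfy the criterion.

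Characteristic zero is essential to the method. In positive characteristic,
$F$-finite local rings have lim Cohen--Macaulay sequences \cite{BHM}, so
\eqref{eq:main-bound} cannot hold for them. This is also why
Corollary~\ref{cor:cofinal}(b) is restricted to faithful modules: the proof
says nothing about modules supported on the special fibre. We do not know
whether the bound $3$ in that statement can be lowered to $2$ in every
dimension. The constants $K$, $Q$ and $\varepsilon^{-1}$ are effective but
very large, and we have made no attempt to minimize the multiplicity of
the rings.

\end{document}
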